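\documentclass[final]{elsarticle}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}

\def\eps{\varepsilon}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}

\begin{document}

\begin{frontmatter}
\title{Rainbow matchings in edge-coloured triangle-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an edge-coloured graph $G$, let $\delta^c(G)$ be the least number of colours seen at a vertex.
We show that, for large $k$, every edge-coloured triangle-free graph $G$ with $\delta^c(G)\ge k$ has a rainbow matching of size $k-1$.
This is sharp.
It extends Montgomery's theorem on the Ryser--Brualdi--Stein conjecture to arbitrary colourings of triangle-free graphs, and it proves a conjecture of Li and Wang for large even~$k$.

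We also show that $G$ has a rainbow matching of size $k$ as soon as it has $2k+3$ vertices.
For bipartite graphs this improves Lo's bound of $(3+o(1))k$ vertices to within three of the trivial lower bound.
\end{abstract}
\end{frontmatter}

\section{Introduction}

All graphs in this paper are finite and simple.
An edge-colouring is \emph{proper} if each colour class is a matching, and colourings are not assumed to be proper unless we say so.
A matching is \emph{rainbow} if it repeats no colour.
The \emph{colour degree} $d^c(v)$ counts the colours that appear at the vertex $v$, and $\delta^c(G)$ is its minimum over the vertices of~$G$.

The Ryser--Brualdi--Stein conjecture, which goes back to~\cite{Ryser}, asserts that every properly $k$-edge-coloured $K_{k,k}$ has a rainbow matching of size $k-1$, and one of size $k$ if $k$ is odd.
Rainbow matchings of sizes $k-\sqrt k$, $k-O(\log^2k)$ and $k-O(\log k/\log\log k)$ were found by Woolbright~\cite{Wool}, by Hatami and Shor~\cite{HS} and by Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY}, respectively.
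Montgomery~\cite{Mont} reached $k-1$ for all large~$k$.

Much less is known if only $\delta^c(G)\ge k$ is assumed.
In general one can guarantee a rainbow matching of size $\lceil k/2\rceil$ for $k\ge4$, as shown by Kostochka and Yancey~\cite{KY}, and $K_{k+1}$ has no larger matching.
For bipartite graphs, Li and Wang~\cite{LW} obtained size $\lceil 2k/3\rceil$ for $k\ge3$.
They conjectured that the Ryser--Brualdi--Stein bounds remain valid, that is, $k-1$ for even $k$ and $k$ for odd~$k$.
Wang~\cite{Wang} obtained size $\lfloor 2k/3\rfloor$ in properly edge-coloured triangle-free graphs.
We prove the following.

\begin{thm}\label{thm:one}
For all sufficiently large $k$, every edge-coloured triangle-free graph $G$ with $\delta^c(G)\ge k$ has a rainbow matching of size $k-1$.
\end{thm}

The addition table of $\mathbb Z_k$ shows that this is best possible for every even~$k$.
In particular, the conjecture of Li and Wang holds for all large even~$k$.

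Wang~\cite{Wang} also asked how many vertices force a rainbow matching of size~$k$.
His question concerned proper colourings, for which Gy\'arf\'as and S\'ark\"ozy~\cite{GS} showed that $4k-3$ vertices are enough and that $2k$ vertices give size $k-2k^{2/3}$.
For arbitrary colourings, Kostochka, Pfender and Yancey~\cite{KPY} gave the bound $17k^2/4$, and Lo and Tan~\cite{LT} gave $4k-4$ for $k\ge4$.
Lo~\cite{Lo} reduced this to $7k/2+2$, and to $(3+\eps)k+\eps^{-2}$ for bipartite graphs, where $0<\eps\le1/2$.
He singled out the range between $2k$ and $3k$ as needing a different approach.
For triangle-free graphs we cover all of this range but two values.

\begin{thm}\label{thm:two}
For all sufficiently large $k$, every edge-coloured triangle-free graph $G$ on at least $2k+3$ vertices with $\delta^c(G)\ge k$ has a rainbow matching of size~$k$.
\end{thm}

Any matching of size $k$ needs $2k$ vertices, and for even $k$ the example above shows that $2k$ do not suffice.

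When $G$ is close to $K_{k,k}$, both theorems rest on a result about $3$-uniform hypergraphs, or \emph{$3$-graphs}.
A $3$-graph is \emph{linear} if any two edges share at most one vertex.

\begin{thm}\label{thm:core}
Let $\gamma>0$ and let $n$ be sufficiently large.
Let $H$ be a linear $3$-partite $3$-graph on $3n+3$ vertices, with at least $n$ vertices in each class and minimum degree at least $n-n^{1-\gamma}$.
Then $H$ has a matching of size~$n$.
\end{thm}

Here $3n+3$ cannot be replaced by $3n+2$.
Indeed, let $s\ge2$, let $g\in\mathbb Z_2^s$ be nonzero, and delete the columns $0,g$ and the symbols $0,g$ from the addition table of $\mathbb Z_2^s$.
A matching of size $2^s-2$ would miss two distinct rows with sum zero.

The closest earlier results are those of Montgomery~\cite{Mont}, in the form stated by Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite[Section~2.3]{BMMP}.
They apply to more general hypergraphs, but they require spare vertices in two classes, or $100$ spare vertices in one class.
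We need three spare vertices in one class.
Our argument is different and does not analyse the algebraic structure of~$H$.
Taking all three classes of size $n+1$, it also gives a short proof of Montgomery's theorem.

In Section~\ref{sec:rainbow} we deduce Theorems~\ref{thm:one} and~\ref{thm:two} from Theorem~\ref{thm:core}, whose proof occupies Section~\ref{sec:core}.

\section{Existence of rainbow matchings}\label{sec:rainbow}

Let $c(e)$ denote the colour of an edge~$e$.
The order, maximum degree and independence number of $G$ are $|G|$, $\Delta(G)$ and $\alpha(G)$.
If $G$ is triangle-free, then every neighbourhood is independent, so
\begin{equation}\label{eq:tf}
\Delta(G)\le\alpha(G)\qquad\text{and}\qquad |G|\le\alpha(G)(\alpha(G)+1).
\end{equation}

We use Chernoff's bounds and McDiarmid's inequality~\cite{McD}.
The latter says that if a function $f$ of independent variables changes by at most $b_i$ when the $i$th variable is changed, then $\PP(|f-\EE f|\ge t)\le2\exp(-2t^2/\sum b_i^2)$.
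We also need the following special case of a theorem of Ehard, Glock and Joos~\cite[Theorem~1.2]{EGJ}.

\begin{thm}\label{thm:EGJ}
Let $\Delta$ be sufficiently large, and let $H$ be a linear $3$-graph with maximum degree at most $\Delta$ and at most $\Delta^{10}$ edges.
Let $E_1,\dots,E_s\subseteq E(H)$, where $s\le\Delta^{10}$ and each $|E_i|\ge\Delta^{3/2}$.
Then $H$ has a matching $M$ with $|M\cap E_i|\ge(1-\Delta^{-1/900})|E_i|/\Delta$ for all~$i$.
\end{thm}

We apply this to a properly edge-coloured graph through the linear $3$-graph with edges $\{x,y,c(xy)\}$, whose matchings are the rainbow matchings of the graph.

We begin with an augmentation procedure, which is a form of the alternating tree arguments in~\cite{Wool,Drisko}.
Suppose that $\delta^c(G)\ge k$ and that $I$ is an independent set.
An \emph{$I$-matching} is a rainbow matching all of whose edges meet~$I$.
Let $M$ be an $I$-matching of size $k-d$, where $d\ge1$.
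For $Y\subseteq V(M)\setminus I$, let $C(Y)$ consist of the colours not on $M$ and the colours of the edges of $M$ that meet~$Y$.
For $v\in I$, let $N_Y(v)$ be the set of neighbours $y$ of $v$ with $c(vy)\in C(Y)$.
Only $k-d-|Y|$ colours lie outside $C(Y)$, so $|N_Y(v)|\ge|Y|+d$.
Equivalently,
\begin{equation}\label{eq:gain}
|N_Y(v)\setminus Y|\ge d+|Y\setminus N_Y(v)|.
\end{equation}
A \emph{search} starts with $Y_0=\emptyset$.
At step $i$ it uses a vertex $v_i\in I\setminus V(M)$ that it has not used before, and sets $Y_i=Y_{i-1}\cup N_{Y_{i-1}}(v_i)$.
It \emph{ends} as soon as $Y_i\not\subseteq V(M)$.

\begin{prp}\label{prp:search}
If a search ends at step $s$, then there is an $I$-matching $M'$ of size $|M|+1$ with $V(M')\cap I\subseteq V(M)\cup\{v_1,\dots,v_s\}$.
\end{prp}

\begin{proof}
Add to $M$ an edge $v_sy$ with $y\in Y_s\setminus V(M)$.
If its colour already appears on $M$, then it appears on the edge at some $y'\in Y_{s-1}$.
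Let $j<s$ be least with $y'\in Y_j$, and replace that edge by $v_jy'$, whose colour is in $C(Y_{j-1})$.
Continue in this way.
The indices decrease strictly, so no vertex is used twice and we eventually add an edge whose colour is not on~$M$.
\end{proof}

By~\eqref{eq:gain}, every step adds at least $d$ vertices.
This already gives the following version of Drisko's theorem~\cite{Drisko}.

\begin{cor}\label{cor:drisko}
If $\delta^c(G)\ge k$ and $\alpha(G)\ge2k-1$, then $G$ has a rainbow matching of size~$k$.
\end{cor}

\begin{proof}
Let $I$ be a maximum independent set.
An $I$-matching of size less than $k$ misses at least $k$ vertices of $I$, and a search ends within $k$ steps.
\end{proof}

So far we have used only the colour degrees in~$I$.
The idea of the next lemma is that the colour degrees outside $I$ make the last term in~\eqref{eq:gain} large, so that a search ends much sooner.

\begin{lma}\label{lma:large}
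Let $k$ be sufficiently large, and let $G$ be triangle-free with $\delta^c(G)\ge k$ and $\alpha(G)\ge k+k^{0.9}$.
Then $G$ has a rainbow matching of size~$k$.
\end{lma}

\begin{proof}
Let $I$ be a maximum independent set.
By Corollary~\ref{cor:drisko} and~\eqref{eq:tf}, we may assume that $|I|<2k$ and $|G|\le4k^2$.
For $y\notin I$, form $I_y\subseteq I$ by taking all non-neighbours of $y$ in $I$, and one neighbour for each colour on the edges from $y$ to~$I$.
Since $|N(y)|\le|I|$,
\[
|I_y|\ge|I\setminus N(y)|+k-|N(y)\setminus I|\ge k.
\]
Put $r=\lfloor k^{0.9}/2\rfloor$.
By Chernoff's bound for a random $r$-subset of $I$, there is $R\subseteq I$ with $|R|=r$ and $|R\cap I_y|\ge r/3$ for all $y\notin I$.

Take a largest $I$-matching avoiding $R$, and suppose that its size is $k-d<k$.
It misses at least $r$ vertices of $I\setminus R$, and a search using these does not end.
Hence $rd\le k$, and so $d\le3k^{0.1}$.

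We now enlarge the matching $d$ times, each time by a search that uses at most $k^{0.7}$ new vertices of~$R$.
At any moment, let $R'$ be the set of vertices of $R$ that no search has used so far.
By Proposition~\ref{prp:search}, $R'$ is disjoint from the current matching.
As at most $3k^{0.8}$ vertices are used in total, $|R'\cap I_y|\ge r/4$ for all $y\notin I$.

At each step, with current set $Y$, choose $v\in R'$ to maximise $|N_Y(v)\setminus Y|$.
Let $t=\lceil k^{0.4}\rceil$, and call the step \emph{slow} if it adds fewer than $t$ vertices.
Suppose that a slow step starts from $Y$.
Consider a later step of the same search that starts from $Y'$, where $s=|Y'\setminus Y|$ satisfies $16t\le s\le r/8$.
At that time there are at least $sr/4$ pairs $(v,y)$ with $y\in Y'\setminus Y$ and $v\in R'\cap I_y$.
At most $rt$ of them have $y\in N_Y(v)$, because the earlier step was slow.
At most $s^2\le sr/8$ of them are edges with a colour in $C(Y')\setminus C(Y)$, by the definition of~$I_y$.
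So at least $sr/8-rt\ge rt$ of them have $y\notin N_{Y'}(v)$.
Thus some $v\in R'$ has $|Y'\setminus N_{Y'}(v)|\ge t$, and by~\eqref{eq:gain} the later step is not slow.

It follows that, counting from any slow step, at most $16t$ slow steps occur before the set has grown by more than $r/8$.
The search therefore ends within
\[
16t(8k/r+1)+k/t+1\le k^{0.7}
\]
steps, as required.
\end{proof}

In the remaining cases, \eqref{eq:tf} gives $\Delta(G)\le k+k^{0.9}$, and the colouring is nearly proper.
At each vertex choose one edge of each colour present, and let $G'$ consist of the edges chosen at both ends.
Then $G'$ is properly edge-coloured and
\begin{equation}\label{eq:proper}
|E(G)\setminus E(G')|\le k^{0.9}|G|.
\end{equation}

\begin{lma}\label{lma:regular}
Let $k$ be sufficiently large, and let $G$ be triangle-free with $\delta^c(G)\ge k$, $\alpha(G)\le k+k^{0.9}$ and $|G|\ge5k/2$.
Then $G$ has a rainbow matching of size~$k$.
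\end{lma}

\begin{proof}
Note that $|G|\le4k^2$ by~\eqref{eq:tf}.
Call a colour \emph{large} if it has at least $1.1k$ edges in $G'$, and \emph{small} otherwise.
Let $p$ be the number of large colours.
Every vertex sees at least $k-p$ small colours in~$G$.

Suppose that $p\le0.999k$.
By~\eqref{eq:proper}, the number of edges of small colours in $G'$ is at least $|G|((k-p)/2-k^{0.9})\ge1.2k(k-p)$.
Keep these edges and exactly $\Delta=\lceil1.1k\rceil$ edges of each large colour.
Theorem~\ref{thm:EGJ} gives a rainbow matching of size at least $(1-o(1))(p+1.09(k-p))\ge k$.

Suppose instead that $p>0.999k$, and let $q=\max\{k-p,0\}$.
Since $\alpha(G)\ge k\ge2q$, Corollary~\ref{cor:drisko} gives a rainbow matching $M_1$ of size $q$ in small colours.
Choose $k-q$ large colours.
Each has at least $1.09k$ edges in $G'-V(M_1)$.
We finish with the sampling trick of~\cite{CPS}.
Put each vertex of $G'-V(M_1)$ in a set $W$ independently with probability $1/100$.
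With high probability, each chosen colour has at least $10^{-5}k$ of these edges inside $W$ and at least $1.05k$ disjoint from~$W$.
Keep exactly $\lceil1.05k\rceil$ of the latter in each colour.
Theorem~\ref{thm:EGJ} gives a rainbow matching among them that uses all but $o(k)$ of the chosen colours.
The other colours can be added greedily inside~$W$.
\end{proof}

The last case is that of nearly complete bipartite graphs.
The division of the proof according to the number of large colours follows~\cite{MPS,Mont}.

\begin{lma}\label{lma:bip}
Let $k$ be sufficiently large and let $m\in\{k-1,k\}$.
Let $G$ be a bipartite graph with $\delta^c(G)\ge k$ whose classes $A,B$ have size at most $k+k^{0.9}$.
If $|G|+k\ge3m+3$, then $G$ has a rainbow matching of size~$m$.
\end{lma}

\begin{proof}
We have $|A|,|B|\ge k$ and $e(G)\ge k^2$.
By~\eqref{eq:proper}, $e(G')\ge k^2-3k^{1.9}$, and all but at most $5k^{1.9}$ pairs in $A\times B$ are edges of~$G'$.
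Put $\eps=k^{-1/10000}$.
This time call a colour \emph{large} if it has at least $(1-\eps)k$ edges in $G'$, and \emph{small} otherwise.
Let $p$ be the number of large colours.

\medskip\noindent
\textbf{Case 1: $p\le(1-\eps)k$.}
For each vertex $v$, fix a set $N_v$ of $\lceil\eps k\rceil$ vertices joined to $v$ in $G$ by distinct small colours.
For $x\in A$ and $y\in B$, let $E_{xy}$ be the set of edges $x'y'$ of $G'$ such that $y'\in N_x$, $x'\in N_y$ and the colours $c(xy')$, $c(x'y')$, $c(x'y)$ are distinct.
Then
\[
|E_{xy}|\ge\eps^2k^2-5k^{1.9}-3\lceil\eps k\rceil\ge\eps^2k^2/2.
\]
Reserve each small colour with probability $\eps$, and discard each edge of a large colour with probability $\eps$, all independently.
Let $G''$ consist of the edges of $G'$ that are neither discarded nor of a reserved colour.
Let $F_{xy}$ be the set of $x'y'\in E_{xy}\cap E(G'')$ for which $c(xy')$ and $c(x'y)$ are reserved.
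Thus $\EE|F_{xy}|=\eps^2(1-\eps)|E_{xy}|$.

The decision about a small colour with $j$ edges in $G'$ changes $e(G'')$ by at most~$j$.
It changes $|F_{xy}|$ by at most $j$ too, except for $O(k)$ colours, which change it by $O(k)$.
So McDiarmid's inequality applies with $\sum b_i^2=O(k^3)$.
Together with Chernoff's bound, it gives an outcome with the following properties:
\begin{enumerate}
\item[(a)] $|F_{xy}|\ge\eps^4k^2/3$ for all $x\in A$ and $y\in B$;
\item[(b)] $e(G'')\ge(1-\eps)k^2-4k^{1.9}$;
\item[(c)] each vertex and each colour is on at most $(1-\eps)k+2k^{0.9}$ edges of~$G''$.
\end{enumerate}
By Theorem~\ref{thm:EGJ}, $G''$ has a rainbow matching $M$ with $|M|\ge k-k^{0.999}$ and $|M\cap F_{xy}|\ge k^{0.9996}/4$ for all $x,y$.

While the matching has fewer than $k$ edges, take uncovered $x\in A$ and $y\in B$ and replace some $x'y'\in M\cap F_{xy}$ by $xy'$ and $x'y$.
An earlier replacement rules out at most five choices of $x'y'$, namely the edge it removed and two edges for each reserved colour it used.
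So we can keep the matching rainbow until it has size~$k$.

\medskip\noindent
\textbf{Case 2: $p>(1-\eps)k$.}
Counting edges gives $p\le(1+2\eps)k$.
Also, all but at most $3\eps k^2$ pairs in $A\times B$ are edges of $G'$ of large colours.
Call a vertex \emph{exceptional} if it is on fewer than $(1-\sqrt\eps)k$ such edges.
Each class has at most $3\sqrt\eps k$ exceptional vertices.

By Corollary~\ref{cor:drisko}, $G$ has a rainbow matching of size $q=\max\{k-p,0\}$ in small colours.
Using $\delta^c(G)\ge k$, extend it greedily to a rainbow matching $M_1$ of size at most $7\sqrt\eps k$ that covers every exceptional vertex.
At least $p-(|M_1|-q)\ge k-|M_1|$ large colours do not appear on~$M_1$.

Put $n=m-|M_1|$.
The sets $A\setminus V(M_1)$ and $B\setminus V(M_1)$ and the set of unused large colours each have at least $n$ elements.
Together they have at least $|G|+k-3|M_1|\ge3n+3$.
Choose subsets of them, each of size at least $n$, with total size $3n+3$.
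This leaves out only $O(\sqrt\eps k)$ vertices and large colours.
Hence the linear $3$-graph that $G'$ defines on these subsets has minimum degree at least $k-O(\sqrt\eps k)\ge n-n^{1-1/30000}$.
Theorem~\ref{thm:core} now extends $M_1$ by $n$ edges.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:one} and~\ref{thm:two}]
By Lemmas~\ref{lma:large} and~\ref{lma:regular}, we may assume that $\alpha(G)<k+k^{0.9}$ and $|G|<5k/2$.
Andr\'asfai, Erd\H os and S\'os~\cite{AES} proved that a triangle-free graph with minimum degree greater than $2|G|/5$ is bipartite.
So $G$ is bipartite, and both classes have size between $k$ and $k+k^{0.9}$.
Lemma~\ref{lma:bip} applies with $m=k-1$, and it applies with $m=k$ if $|G|\ge2k+3$.
\end{proof}

We do not decide which bipartite graphs with $2k\le|G|\le2k+2$ have a rainbow matching of size~$k$.
This is all that remains of the conjecture of Li and Wang for large $k$, and the case $|G|=2k$ contains Ryser's conjecture.

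\section{Existence of matchings in linear $3$-graphs}\label{sec:core}

Throughout this section, $H$ is as in Theorem~\ref{thm:core}, with classes $V_1,V_2,V_3$ in non-increasing order of size.
We may assume that $\gamma\le1/1000$, and we put $\eps=n^{-\gamma}$.
Every degree in $H$ is $n+O(\eps n)$.
Logarithms are natural, implicit constants may depend on $\gamma$, and $\widetilde O$ hides a fixed power of $\log n$.

As in~\cite{KPSY}, we take a random matching and then complete it by alterations of logarithmic size.
The random matching comes from a bounded number of rounds of the R\"odl nibble~\cite{Rodl}.

\begin{lma}\label{lma:nibble}
There are a constant $\rho$ with $e^{-\gamma/20}\le\rho<1$ and a random matching $M$ in $H$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $\PP(F\subseteq M)=(1+O(\eps|F|))(\rho/n)^{|F|}$ for every matching $F$ in $H$ with $|F|\le10\log n$.
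\item[\rm(ii)] Let $f$ be a function from the subsets of $E(H)$ to $[0,2n]$ that changes by at most $3$ when an edge is added.
Then $|f(M)-\EE f(M)|\le n^{2/3}$ with probability at least $1-\exp(-\log^4n)$.
\item[\rm(iii)] With probability $1-o(1)$, $M$ extends to a matching of size $n-O(\eps n)$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose a small constant $\delta>0$ and then a large constant $R$ so that
\[
\rho=\delta e^{-3\delta}\,\frac{1-e^{-\delta R}}{1-e^{-\delta}}\ge e^{-\gamma/20}.
\]
Note that $\rho<1$.
Put $q_r=e^{-\delta r}$ and $p_r=\delta/(q_{r-1}^2n)$, so that $\sum_{r=1}^Rp_rq_r^3=\rho/n$.
For $1\le r\le R$, mark each edge for round $r$ with probability $p_r$, all independently.
Start with $A_0=V(H)$ and $M=\emptyset$.
In round $r$, \emph{select} the edges inside $A_{r-1}$ that are marked for this round.
Add to $M$ each selected edge that meets no other.
Obtain $A_r$ from $A_{r-1}$ by deleting the vertices of all selected edges.

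We prove (ii) first, and we allow $f$ to depend on the sets $A_r$ in the same way as on~$M$.
Group the marks into independent variables according to the vertex of $V_1$ on the edge.
Let $\Omega$ be the event that the edges at each vertex carry at most $\log^5n$ marks in total.
The expected number at a vertex is $O(1)$, so $\PP(\Omega)\ge1-\exp(-\log^5n)$.

Suppose that two outcomes in $\Omega$ differ in $j$ variables.
Then they differ in $\widetilde O(j)$ marks.
The resulting sets $M,A_1,\dots,A_R$ can differ only within distance $R+1$ of these marks, measured along edges that are marked in either outcome.
So the two values of $f$ differ by $\widetilde O(j)$.
Thus $f$ is $K$-Lipschitz on $\Omega$ in the Hamming distance $d$, for some $K=\widetilde O(1)$.
The function $\omega\mapsto\min_{\omega'\in\Omega}(f(\omega')+Kd(\omega,\omega'))$ is $K$-Lipschitz everywhere and equals $f$ on $\Omega$, and its mean is $\EE f+o(1)$.
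McDiarmid's inequality gives~(ii).

Call $A_r$ \emph{regular} if every vertex of $H$ lies in $q_r^2n+O(\eps n)$ edges whose other two vertices are in $A_r$, with an implicit constant depending on~$r$.
The set $A_0$ is regular.
Condition on the first $r-1$ rounds and suppose that $A_{r-1}$ is regular.
Let $S\subseteq A_{r-1}$ have size $O(\log n)$, and let $F$ be a matching inside~$S$.
By linearity, $(1+O(\eps))|S|q_{r-1}^2n$ edges inside $A_{r-1}$ meet~$S$.
So the probability that the selected edges meeting $S$ are exactly those of $F$ is
\begin{equation}\label{eq:round}
(1+O(\eps|S|))\,p_r^{|F|}e^{-\delta|S|}.
\end{equation}
Take $F=\emptyset$ and $|S|=2$, and use induction on~$r$.
We find that any two vertices both lie in $A_r$ with probability $q_r^2+O(\eps)$, and then by~(ii) that $A_r$ is regular with probability $1-O(n)\exp(-\log^4n)$.

Now let $F$ be as in~(i), and prescribe a round $r(e)$ for each $e\in F$.
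Apply~\eqref{eq:round} in each round $r$, with $S$ the union of the edges with $r(e)\ge r$.
The probability that each $e$ joins $M$ in its prescribed round is
\[
(1+O(\eps|F|))\prod_{e\in F}p_{r(e)}q_{r(e)}^3.
\]
The failure of regularity is negligible here, as the product is $\exp(-O(\log^2n))$.
Summing over the prescriptions gives~(i).

Let $U=V(H)\setminus V(M)$.
By (i) with $|F|\le2$, any two vertices both lie in $U$ with probability $(1-\rho)^2+O(\eps)$.
By~(ii), with probability $1-o(1)$ all degrees in $H[U]$ are $(1-\rho)^2n+O(\eps n)$.
Theorem~\ref{thm:EGJ} then gives a matching in $H[U]$ that misses $O(\eps n)$ vertices, which proves~(iii).
\end{proof}

Call a set $Q$ of six vertices \emph{admissible} if $|Q\cap V_i|=|V_i|-n+1$ for each~$i$.
Every matching of size less than $n$ misses an admissible set.
A \emph{$Q$-absorber} is a matching $F$ avoiding $Q$ such that $H[V(F)\cup Q]$ has a matching of size $|F|+1$.
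For matchings $F$ and $F'$, write $F\sim F'$ if they share an edge and $F\cup F'$ is a matching.
Put
\[
L=\lceil\log_2n\rceil+1\qquad\text{and}\qquad\ell=2L+7.
\]

The next lemma is the main step.
Its absorbers contain two walks of length $L$, along which we repeatedly choose between two ways to continue.
Closing up a walk costs a factor of $n$ in the expected number of absorbers in $M$, and the $2^{L-1}\ge n$ possible shapes of the walk pay for this.

\begin{lma}\label{lma:absorb}
For every admissible $Q$, there is a nonempty multiset $\mathcal A$ of $Q$-absorbers of size $\ell$ such that, with $\mu=|\mathcal A|n^{-\ell}$, every $F\in\mathcal A$ satisfies
\begin{equation}\label{eq:overlap}
\sum_{F'\in\mathcal A\,:\,F'\sim F}n^{-|F'\setminus F|}=\widetilde O(\mu/n).
\end{equation}
\end{lma}

\begin{proof}
For $a$ and $b$ in different classes, let $a\circ b$ be the third vertex of the edge containing them, if there is one.
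For fixed $b$, the map $a\mapsto a\circ b$ is injective, and it is defined for all but $O(\eps n)$ vertices of either class not containing~$b$.

The triple $(|V_1|-n,|V_2|-n,|V_3|-n)$ is $(3,0,0)$, $(2,1,0)$ or $(1,1,1)$.
In each case we can write $Q=\{u_1,u_2,u_3,s_1,s_2,s_3\}$ with
\[
u_i\in V_i\ \ (i=1,2,3),\qquad s_1\in V_1,\qquad s_2\notin V_2,\qquad s_3\notin V_3.
\]
We build two sets of edges, $F$ and $F^+$, by a random process.
It is abandoned if it calls for an undefined product.
A \emph{move} $(a,b)\to(a',b')$ starts from two vertices in different classes.
Its \emph{pivot} is $w=a\circ b$.
It chooses $a'$ uniformly from the class of $a$ and sets $b'=w\circ a'$.
It then puts $\{w,a',b'\}$ in $F$ and $\{w,a,b\}$ in~$F^+$.
The process is as follows.
\begin{enumerate}
\item[(a)] Choose $x_1\in V_1$ and $x_2\in V_2$ uniformly, set $x_3=x_1\circ x_2$, and put $\{x_1,x_2,x_3\}$ in~$F$.
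The pivot of this edge is~$x_1$.

\item[(b)] Make the four moves
\begin{align*}
(s_2,x_2)&\to(z_2,t_2),& (t_2,x_1)&\to(v_2,y_2),\\
(s_3,x_3)&\to(z_3,t_3),& (t_3,y_2)&\to(v_3,y_3).
\end{align*}
Thus $t_i,v_i\in V_i$ and $y_i\in V_1$ for $i=2,3$.

\item[(c)] Run \emph{walk $2$} from the triple $\{u_1,v_2,u_3\}$ and \emph{walk $3$} from the triple $\{s_1,u_2,v_3\}$.
A walk consists of $L$ moves, each of which replaces two vertices of the current triple.
The first move of walk $i$ is made on $v_i$ and the vertex in~$V_1$.
Each later move is made on the vertex that sat out the previous move and on one of the two new vertices, chosen by a fair coin.

\item[(d)] For $i=2,3$, let $\{a,b,g\}$ be the last triple of walk $i$, where $g$ sat out the last move.
Name $a$ and $b$ by a fixed rule so that $b$ is not in the class of~$z_i$.
Set
\[
w_i=g\circ a,\qquad w_i^*=b\circ z_i,\qquad f_i=w_i\circ w_i^*.
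\]
Here $w_i$ is in the class of $b$ and $w_i^*$ is not.
Put $\{g,a,w_i\}$ and $\{b,z_i,w_i^*\}$ in~$F^+$.
Put the \emph{closing edge} $\{w_i,w_i^*,f_i\}$ in $F$, with pivot~$w_i$.
\end{enumerate}
We have listed $\ell$ edges for $F$ and $\ell+1$ edges for~$F^+$.
Let $W$ be the union of the $2L$ edges put in $F$ in~(c).
Call an outcome \emph{good} if the process is completed, the $3\ell$ vertices listed for $F$ are distinct and outside $Q$, and every edge of $H[W]$ is in $F\cup F^+$.
In a good outcome, $F^+$ is a matching with vertex set $(V(F)\cup Q)\setminus\{y_3,f_2,f_3\}$, so $F$ is a $Q$-absorber.

\begin{clm}\label{clm:good}
The outcome is good with probability $1-o(1)$.
\end{clm}

\begin{proof}[Proof of Claim]
Fix the coins, and set aside $w_i^*$ and $f_i$ for the moment.
Group the other vertices of $F$ by the last random choice on which they depend.
The first two groups are $\{x_1\}$ and $\{x_2,x_3,s_2\circ x_2,s_3\circ x_3\}$.
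Every other group consists of the two new vertices of a move and one further pivot, which is the product of one of them with an earlier vertex.
Given the earlier choices, each member of a group is an injective function of the last choice.
So it is undefined with probability $O(\eps)$, and it lies in $Q$ or in an earlier group with probability $O(\ell/n)$.

Within a group, each further pivot is the product of a vertex of the new edge with a vertex outside that edge.
By linearity it lies outside the edge.
Also $s_2\circ x_2=s_3\circ x_3$ has probability at most $1/n$, as we see by fixing $x_2$ and varying~$x_1$.

Two vertices of $W$ from one group are either in the same class or in a common edge of $F\cup F^+$.
So any further edge of $H[W]$ meets three different groups.
Its last vertex is determined by the other two, and hence such an edge exists with probability $O(\ell^3/n)$.

It remains to consider $w_i^*$ and~$f_i$.
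The walks depend only on $v_2$, $v_3$ and the choices in~(c).
Given these, $w_i^*$ and $f_i$ are injective functions of $z_i$ alone.
So they are defined with probability $1-O(\eps)$, and they coincide with a vertex not depending on $z_i$ with probability $O(\ell/n)$.
Apart from $z_i$ itself, the other vertices that depend on $z_i$ are as follows.
For $i=2$ they are $t_2$, $t_2\circ x_1$ and $y_2$, which are injective in $x_2$ when the other choices are fixed, and $t_3\circ y_2$ and $y_3$, which are injective in~$z_3$.
For $i=3$ they are $t_3$, which is injective in $x_1$, and $t_3\circ y_2$ and $y_3$, which are injective in~$z_2$.
So each of them equals $w_i^*$ or $f_i$ with probability $O(1/n)$.
Finally, $w_i^*$ is not in the class of $z_i$ and $f_i$, and $f_i=z_i$ would force $w_i=b$.

The total probability of failure is $O(\ell\eps+\ell^3/n)=o(1)$.
\end{proof}

Let $\mathcal A$ contain one copy of $F$ for each good outcome.
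The process tosses $2(L-1)$ coins and chooses $\ell-1$ vertices, so Claim~\ref{clm:good} gives
\[
\mu=(1+o(1))\,4^{L-1}/n.
\]

From now on fix $F\in\mathcal A$, together with its $F^+$ and~$W$.
Say that a pivot \emph{hits} if it lies in~$V(F)$.
Consider the following \emph{modified process}.
Whenever a pivot in (a), (b) or (c) hits, we ignore the corresponding random choice and take the edge of $F$ through that pivot.

Suppose that $F'\in\mathcal A$ and $F'\sim F$, and that $F$ contains $h$ closing edges and $j$ other edges of~$F'$.
An edge of $F'$ belongs to $F$ exactly when its pivot hits.
So the modified process has the outcome $F'$ with probability $(1+o(1))4^{-(L-1)}n^{-(\ell-1-j)}$, while $n^{-|F'\setminus F|}=n^{-(\ell-j-h)}$.
Let $\mathcal E$ be the event that the modified process produces some $F'\in\mathcal A$ with $F'\sim F$.
Then the left side of~\eqref{eq:overlap} is $(1+o(1))\mu\,\EE[n^h\mathbf 1_{\mathcal E}]$, and it is enough to show that
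\begin{equation}\label{eq:goal}
\EE[n^h\mathbf 1_{\mathcal E}]=\widetilde O(1/n).
\end{equation}

The two processes agree until the first hit.
In the original process, each pivot takes any given value with probability at most $1/n$.
So some pivot hits with probability at most $3\ell^2/n$, which deals with $h=0$.
For $i=2,3$, let $\mathcal E_i$ be the event that the $L$ edges chosen in walk $i$ are defined and pairwise disjoint, and that $w_i$ hits.

\begin{clm}\label{clm:walk}
From any starting vertex $v_i$, the event $\mathcal E_i$ has probability $\widetilde O(1/n)$.
\end{clm}

\begin{proof}[Proof of Claim]
Consider the $L$ pivots of the walk, followed by~$w_i$.
If one of them does not hit, then the next is an injective function of a fresh random choice, and it hits with probability at most $3\ell/n$.
So we need only bound the probability that $\mathcal E_i$ holds and all these pivots hit.
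In that case the walk is determined by its coins, and it passes through $L$ distinct edges of~$F$.

Call move $j$ \emph{special} if $j\le2$, or if one of the edges chosen in moves $j-2$, $j-1$ and $j$ is among the seven edges of $F$ outside~$W$.
At most $23$ moves are special.
Suppose that move $j$ is not special.
It is made on a vertex $g$ of the edge chosen in move $j-2$ and a vertex $a$ of the edge chosen in move $j-1$.
The edge $\{g,a,g\circ a\}$ lies in $W$ and meets three edges of~$F$.
As $F$ comes from a good outcome, this is the unique edge of $F^+$ through~$g$.
So the coin for move $j$ is determined by the earlier moves.

The coin sequence is therefore determined by the positions of the special moves and their coins.
This leaves at most $(2L+1)^{23}$ sequences, each of probability $2^{-(L-1)}\le1/n$.
\end{proof}

Let $J$ be a nonempty subset of $\{2,3\}$.
We bound the probability that $\mathcal E$ holds and the closing edges of the walks in $J$ belong to~$F$.
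This requires $\mathcal E_i$ for all $i\in J$.
Given $v_2$ and $v_3$, the two walks are independent of each other and of the rest of (a) and~(b).

Some pivot in (a) or (b) hits with probability $\widetilde O(1/n)$.
By Claim~\ref{clm:walk}, this case contributes $\widetilde O(n^{-|J|-1})$.
If none of these pivots hits, then $z_2,z_3,v_2,v_3$ are the unmodified random choices.
We may sample these four independently in advance and run the walks from $v_2$ and $v_3$ before looking at $z_2$ and~$z_3$.
For $i\in J$, the closing edge has to be the edge of $F$ through~$w_i$.
This determines $w_i^*$, and hence $z_i=b\circ w_i^*$.
So this case contributes $\widetilde O(n^{-2|J|})$.

In total the probability is $\widetilde O(n^{-|J|-1})$.
Multiplying by $n^{|J|}$ and summing over $J$ proves~\eqref{eq:goal}.
\end{proof}

To find absorbers for all $Q$ at once, we count disjoint ones, as Bollob\'as~\cite{Boll} did for cliques in random graphs.

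\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $M$ be the random matching of Lemma~\ref{lma:nibble}.
Fix an admissible $Q$, and let $\mathcal A$ and $\mu$ be given by Lemma~\ref{lma:absorb}.
Let $X$ be the number of members of $\mathcal A$ contained in~$M$.
Let $D$ be the number of ordered pairs of them, possibly equal, that share an edge.
Let $Y_Q$ be the largest number of them that are pairwise edge-disjoint.
Tur\'an's theorem gives $X^2\le Y_QD$, so $(\EE X)^2\le\EE Y_Q\,\EE D$ by the Cauchy--Schwarz inequality.

Since $2\ell\le6\log n$, Lemma~\ref{lma:nibble}(i) and~\eqref{eq:overlap} give
\[
\EE X=(1+o(1))\rho^\ell\mu\qquad\text{and}\qquad\EE D=\widetilde O(\mu^2/n).
\]
Also $\rho^{2\ell}\ge n^{-0.3\gamma}$, and hence $\EE Y_Q\ge n^{1-\gamma/3}$.
Adding an edge to $M$ changes $Y_Q$ by at most one, and $Y_Q\le|M|\le2n$.
Apply Lemma~\ref{lma:nibble}(ii) to $\min\{Y_Q,2n\}$ for each of the $O(n^6)$ admissible sets.
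Together with~(iii), this allows us to fix $M$ so that $Y_Q\ge n^{1-\gamma/2}$ for every admissible $Q$, and so that $M$ extends to a matching $M^*$ of size $n-O(n^{1-\gamma})$.

While $|M^*|<n$, take an admissible set $Q$ that $M^*$ misses and a $Q$-absorber $F\subseteq M\cap M^*$ of size~$\ell$.
Replace $F$ by a matching of size $\ell+1$ in $H[V(F)\cup Q]$.
This enlarges $M^*$ by one edge.
Altogether these replacements remove $O(\ell n^{1-\gamma})<n^{1-\gamma/2}$ edges of $M$, so a suitable absorber is always available.
We end with a matching of size~$n$.
\end{proof}

\end{document}
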